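\documentclass[11pt]{amsart}
\usepackage{palatino}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\df}[1]{{\sc #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\dv}{div}
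\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{SCALAR CURVATURE AND TIGHT CURL EIGENFIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A unit curl eigenfield with eigenvalue $\lambda\neq0$ on a closed
Riemannian 3-manifold is orthogonal to a contact structure. We prove
that if the scalar curvature is at least $\frac32\lambda^2$, its value
for the Hopf field, then the universal cover is the standard
\df{tight} contact sphere. For every smaller constant there are
\df{overtwisted} examples. If the scalar curvature exceeds
$\frac12\lambda^2$, we show that a field which minimizes energy for
its helicity is tight. We also replace the pinching hypothesis in the
contact sphere theorem by a weaker lower bound on Ricci curvature. The
proofs use the Seiberg--Witten equations to pass from an overtwisted
disk to a small eigenvalue of curl.
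\end{abstract}

\maketitle

\section{Introduction}

Curl eigenfields are steady flows of an ideal fluid, and those with no
zeros and nonzero eigenvalue are orthogonal to contact structures
\cite{EG}. We consider eigenfields of constant speed. Thus $(M,g)$ is
a closed connected oriented Riemannian 3-manifold, and $\alpha$ is a
1-form with
\[
 |\alpha|=1,\qquad \ast\,d\alpha=\lambda\alpha,\qquad
 \lambda=\text{const}>0 .
\]
The metric is then called \df{compatible} with $\xi=\ker\alpha$. Every
positive cooriented contact structure has compatible metrics
\cite{CH}. The model is the Hopf field on a round sphere, where
$\Ric=\frac12\lambda^2g$ and $\Scal=\frac32\lambda^2$. It minimizes
energy, and its contact structure is tight.

Etnyre and Ghrist \cite{EG} asked whether, for a nonvanishing curl
eigenfield, the first of these properties implies the second. Ghrist
and Komendarczyk \cite{GK} found overtwisted minimizers, of
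nonconstant speed, and conjectured that unit Killing eigenfields are
tight minimizers. Peralta-Salas and Slobodeanu \cite{PS} showed that
such fields need not minimize, but that they do when
$\Scal\ge\frac32\lambda^2$. Without symmetry, the basic result in
positive curvature is the contact sphere theorem of Etnyre,
Komendarczyk and Massot \cite{EKM}. As improved by Ge and Huang
\cite{GH}, it says that $\xi$ is tight if a compatible metric has
$\frac14$-pinched sectional curvature.

\begin{question}
In the absence of symmetry, does a lower bound on scalar or Ricci
curvature, alone or together with energy minimization, force $\xi$ to
be tight?
\end{question}

The answer is yes. We prove the following.
\begin{itemize}
\item[(A)] If $\Scal\ge\frac32\lambda^2$, the universal cover of
$(M,\xi)$ is the standard contact $S^3$. If $\Scal\ge2\lambda^2$, the
field also minimizes energy (Theorem \ref{th:scal}). Both constants
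are optimal (Proposition \ref{pr:sharp}).
\item[(B)] If $\Scal>\frac12\lambda^2$ and the field minimizes energy
for its helicity, then $\xi$ is tight. On $S^3$, under the same
curvature bound, tightness is \emph{equivalent} to an explicit
inequality between energy and helicity (Theorem \ref{th:principal}).
\item[(C)] If $\Ric\ge\frac18\lambda^2g$, the universal cover is the
standard contact $S^3$ (Theorem \ref{th:ricci}). Every
$\frac14$-pinched compatible metric satisfies this bound (Proposition
\ref{pr:pinch}), so the sphere theorems of \cite{EKM,GH} are special
cases.
\end{itemize}
Statement (A) also gives a sharp sphere theorem for CR 3-manifolds,
with no embeddability hypothesis (Corollary \ref{co:CR}).

The arguments of \cite{EKM,GH} confine holomorphic curves by means of
convex functions, which our hypotheses do not supply. Instead we
complete the tip of the metric cone over $M$ by a symplectic cap, and
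study the Seiberg--Witten equations on the result. Positive curvature
makes the solutions compact and lets Taubes' uniqueness argument
\cite{Taubes} work at the tip. The key point is that Taubes' solution
is cut out transversely exactly when curl has no eigenvalue in
$(0,\lambda/2)$. If $\xi$ is overtwisted, a theorem of Etnyre and
Honda \cite{EH} provides a cap on which the count of solutions
vanishes, so such an eigenvalue must exist. Bochner formulas exclude
it in cases (A) and (C).

Monopoles on the other, expanding, end of this cone were introduced by
Kronheimer and Mrowka \cite{KM}. Cheng and Chiu \cite{CC} combined
monopoles with positive Webster curvature in the case of a Killing
field.

From now on we scale $g$ so that $\lambda=2$. Norms without a
subscript are $L^2$ norms.

\section{Contact structures}

A contact structure is \df{overtwisted} if some embedded disk is
tangent to it at every boundary point, and \df{tight} otherwise. We
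use two results from contact topology.

\begin{theorem}[Eliashberg \cite{Eli}]\label{th:eli}
Every tight contact structure on $S^3$ is contactomorphic to the
standard one, $\xi_{\rm std}$.
\end{theorem}

\begin{theorem}[Etnyre--Honda \cite{EH}]\label{th:EH}
If $(M,\xi)$ is overtwisted, there is a Stein cobordism with concave
boundary $(M,\xi)$ and convex boundary $(S^3,\xi_{\rm std})$.
\end{theorem}

We recall the local geometry of a compatible metric; see
\cite{Blair,CH}. The field $R$ dual to $\alpha$ is the Reeb field. It
is geodesic and divergence free. Let $(R,e_1,e_2)$ be an oriented
orthonormal frame with coframe $(\alpha,\theta^1,\theta^2)$, so that
$d\alpha=2\theta^1\wedge\theta^2$. The rotation $Je_1=e_2$ makes $\xi$
a complex line bundle. The Levi-Civita connection satisfies
$\nabla^g_YR=JY+SY$ for $Y\in\xi$, where $S$ is symmetric and
traceless. In complex notation $SY=\tau\bar Y$, with $\tau$ a section
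of $\xi^{\otimes2}$. We put $s=|\tau|$.

The \df{Tanaka--Webster connection} $\nabla$ on $\xi$ is the
projection of $\nabla^g$ minus $\alpha\otimes J$. Write
$\nabla e_1=\phi\otimes e_2$ and $\theta=\theta^1+i\theta^2$. Then
\begin{equation}\label{eq:structure}
 d\theta=-i\phi\wedge\theta+\tau\,\alpha\wedge\bar\theta,\qquad
 [R,Y]=\nabla_RY-SY .
\end{equation}
The \df{Webster curvature} is $W=-\frac12d\phi(e_1,e_2)$, and $s$ is
the norm $|A_{11}|$ of the pseudohermitian torsion. The Gauss, Riccati
and contracted Codazzi equations of $\xi$ read
\begin{equation}\label{eq:gauss}
\begin{gathered}
 2W-2=\sec(\xi)+1-s^2,\qquad
 \mathrm{Rm}(\cdot,R)R=(1-s^2)I-\nabla^g_RS,\\
 \Ric(R,\cdot)|_\xi=\textstyle\sum_j\ip{(\nabla_{e_j}S)e_j}{\cdot}.
\end{gathered}
\end{equation}
Taking traces gives
\begin{equation}\label{eq:curv}
 \Ric(R,R)=2-2s^2,\qquad \mathrm{tr}_\xi\Ric=4W-4,\qquad
 \Scal=4W-2-2s^2 .
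\end{equation}
For $c>0$, the metric $g_c=c^{-2}\alpha^2+c^{-1}g|_\xi$ is compatible
with the form $\alpha/c$, again with $\lambda=2$. By
\eqref{eq:structure}, its invariants are
\begin{equation}\label{eq:scale}
 W_c=cW,\qquad s_c=cs .
\end{equation}

\begin{lemma}\label{le:comm}
Put $Z=\nabla_{e_1}-i\nabla_{e_2}$ and
$\bar Z=\nabla_{e_1}+i\nabla_{e_2}$. For a section $\sigma$ of
$\xi^{\otimes n}$, with the real inner product,
\[
 \|Z\sigma\|^2=\|\bar Z\sigma\|^2+
 \int_M 4nW|\sigma|^2-4\ip{i\nabla_R\sigma}{\sigma}.
\]
\end{lemma}

\begin{proof}
We have $|Z\sigma|^2-|\bar Z\sigma|^2
=2\ip{\nabla_2\sigma}{i\nabla_1\sigma}
-2\ip{\nabla_1\sigma}{i\nabla_2\sigma}$, whose integral is
$2\int\ip{\sigma}{i(\nabla^2_{12}-\nabla^2_{21})\sigma}$. Since
$[e_1,e_2]=\nabla_1e_2-\nabla_2e_1-2R$, the commutator
$\nabla^2_{12}-\nabla^2_{21}$ equals $-2inW-2\nabla_R$.
\end{proof}

\section{Energy and eigenvalues}

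An exact divergence-free field is one dual to $\ast\,d\beta$ for some
1-form $\beta$. Its \df{energy} is $\|d\beta\|^2$ and its
\df{helicity} is $\Hel(\beta)=\int\beta\wedge d\beta$. Expansion in
eigenforms shows that the least positive eigenvalue of curl is
\[
 \mu_+(g)=\inf\{\|d\beta\|^2/\Hel(\beta):\ \Hel(\beta)>0\}.
\]
We call $\alpha$ \df{principal} if $\mu_+(g)=2$. This means that $R$
has the least energy among exact fields of the same helicity. It
implies that $R$ has the least energy among its images under
volume-preserving diffeomorphisms \cite{AK}, and this is how the
minimizers in \cite{GK,PS} are obtained.

Helicity does not involve the metric, while the energy for $g_c$ is
\begin{equation}\label{eq:Ec}
 E_c(\beta)=\int_M d\beta(e_1,e_2)^2+c\,|\iota_Rd\beta|^2 ,
\end{equation}
with the right side computed using $g$. Hence
\begin{equation}\label{eq:mono}
 \mu_+(g_c)\ge\mu_+(g)\qquad\text{for }c\ge1 .
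\end{equation}

The next identity extends computations made for $S=0$ in \cite{PS}.
We write $\nabla f$ for the component in $\xi$ of the gradient of $f$.

\begin{lemma}\label{le:bochner}
Let $\beta=f\alpha+Y^\flat$, with $Y\in\xi$, be a nonzero co-closed
form with $\ast\,d\beta=\mu\beta$ and $\mu<2$. Then $Y\not\equiv0$.
For $p\ge1$ and $q=6-(1+p)\mu$,
\begin{equation}\label{eq:bochner}
\begin{split}
 0=\int_M&|\bar ZY|^2+(p-1)(Rf)^2
 +p\Bigl|\nabla f+\frac q{2p}JY-SY\Bigr|^2\\
 &+\Bigl(4W-4\mu-\frac{q^2}{4p}-ps^2\Bigr)|Y|^2+(q-4)\ip{SY}{JY}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Put $t=2-\mu$. We have $d\beta(e_1,e_2)=2f-\dv JY$, and
$\iota_Rd\beta$ is dual to $\nabla_RY+SY-\nabla f$. The hypotheses
therefore say that
\[
 \dv JY=tf,\qquad \nabla_RY=-\mu JY+\nabla f-SY,\qquad \dv Y=-Rf .
\]
The first equation shows that $Y\not\equiv0$ and that
\begin{equation}\label{eq:b1}
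 0=\int\ip{\nabla f}{JY}+tf^2 .
\end{equation}
As $R$ preserves volume, $R(\dv Y)=\dv[R,Y]$. Hence
\[
 -\int(Rf)^2=\int(Rf)\dv Y=\int\ip{\nabla f}{[R,Y]}
 =\int\ip{\nabla f}{-\mu JY+\nabla f-2SY}.
\]
By \eqref{eq:b1} this becomes
\begin{equation}\label{eq:b2}
 0=\int(Rf)^2+|\nabla f|^2+\mu tf^2-2\ip{\nabla f}{SY}.
\end{equation}
Finally $ZY=\dv Y-i\dv JY=-Rf-itf$. Lemma \ref{le:comm} with $n=1$,
together with \eqref{eq:b1}, gives
\[
 0=\int|\bar ZY|^2-(Rf)^2-(t^2+4t)f^2+(4W-4\mu)|Y|^2-4\ip{SY}{JY}.
\]
Add $p$ times \eqref{eq:b2} and $q$ times \eqref{eq:b1}. The terms in
$f^2$ cancel, and completing the square gives \eqref{eq:bochner}.
\end{proof}

\begin{proposition}\label{pr:gap}
If $\Scal\ge6$, then $\mu_+(g)>1$ and $b_1(M)=0$. If $\Scal\ge8$, then
$\alpha$ is principal.
\end{proposition}

\begin{proof}
By \eqref{eq:curv}, the second line of \eqref{eq:bochner} is at least
$\Gamma|Y|^2$, where
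\[
 \Gamma=\Scal+2-4\mu-\frac{q^2}{4p}+(2-p)s^2-|q-4|\,s .
\]
So $\Gamma$ cannot be everywhere positive. For $p=1$,
\[
 \Gamma=\Scal-6+(s-|1-\mu|)^2-2(1-\mu)^2,
\]
which is positive if $\Scal\ge8$ and $0<\mu<2$. For $p=\frac32$,
\[
 \Gamma=\Scal-6+\tfrac12(s-|q-4|)^2+6\mu-\tfrac{25}6\mu^2,
\]
which is positive if $\Scal\ge6$ and $0<\mu\le1$.

It remains to exclude $\mu=0$ when $\Scal\ge6$. With $p=\frac32$ and
$q=6$ we have $\Gamma\ge0$, so equality holds in all our estimates.
Thus $\bar ZY=0$ and $\nabla f=SY-2JY$. Moreover $s=2$ and $SY=-2JY$
wherever $Y\ne0$. It follows that $\nabla f=-4JY$, so $f\not\equiv0$.
At a maximum point $x$ of $|f|$ we have $Y=0$, $\bar ZY=0$ and
$ZY\neq0$. Hence $\nabla Y:\xi_x\to\xi_x$ is invertible. In particular
$x$ is a limit of points where $Y\ne0$, and $s(x)=2$. Near $x$, then,
$Y$ lies in a smooth line field, the positive eigenspace of $JS$. Its
derivative at the zero $x$ has rank at most one, a contradiction.
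\end{proof}

\section{Tight principal eigenfields}

We now relate $\mu_+$ to tightness. Up to and including Theorem
\ref{th:criterion} we assume that
\begin{equation}\label{eq:star}
 4W>8+s^2,\qquad\text{equivalently}\qquad \Scal+s^2>6 .
\end{equation}

\begin{definition}
A \df{cap} is a simply connected symplectic 4-manifold $(X,\omega)$
which is the union of a compact piece and an end $(0,1]\times M$, on
which $\omega=d(\rho^2\alpha/2)$ with $\rho\in(0,1]$. We require that
$\int z\wedge z$ be positive definite on some two-dimensional space of
compactly supported closed 2-forms $z$.
\end{definition}

Extend $\rho$ smoothly to $X$, with $\rho\ge1$ off the end. Choose a
compatible almost complex structure whose metric on the end is the
cone metric $d\rho^2+\rho^2g$. A function $u$ supported in the end
satisfies the Hardy and Sobolev inequalities
\begin{equation}\label{eq:hardy}
 \|u/\rho\|\le\|du\|,\qquad \|u\|_{L^4}\le C\|du\| .
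\end{equation}
The first follows by integrating by parts in $\rho$; the boundary term
near $\rho=0$ has the favorable sign. The second follows from the
first and the Sobolev inequality on the cylinder $\R\times M$.

For a real 1-form $A$ put $d_A=d+iA=\partial_A+\db_A$ on functions.
Give the line bundle $\Lambda^{0,2}$ the unitary connection with
$\nabla^{1,0}b=(db)^{1,2}$, and put $\nabla_A=\nabla+iA$. A
\df{spinor} is a pair $\Phi=(a,b)$ of a complex function and a
$(0,2)$-form. We set
\[
 \nabla_A\Phi=(d_Aa,\nabla_Ab),\qquad D_A\Phi=\db_Aa+\db_A^*b .
\]
Up to a factor $\sqrt2$, $D_A$ is the Dirac operator of the canonical
spin$^c$ structure. Let $\Lambda$ be contraction with $\omega$. We
identify self-dual forms with sections of $\R\oplus\Lambda^{0,2}$ in
such a way that
\[
 d^+A=(F_0,F_2),\qquad F_0=-\Lambda\,dA,\qquad F_2=i(dA)^{0,2}.
\]
Let $\kappa$ be $i\Lambda$ of the curvature of $\nabla$. Let
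$N:\Lambda^{1,0}\to\Lambda^{0,2}$ be the Nijenhuis tensor,
$N\sigma=-(d\sigma)^{0,2}$, with operator norm $|N|$.

\begin{lemma}\label{le:weitz}
There are constants $\vartheta\in[\frac12,1)$ and $\eps>0$, depending
only on $(M,g,\alpha)$, with the following property. If $dA$,
$\nabla_A\Phi$ and $\Phi/\rho$ are in $L^2$, then
$\|D_A\Phi\|^2=\int_X(Q+T)$, where
\begin{align*}
 Q={}&(1-\vartheta)\bigl(|\db_Aa|^2+|\nabla_A^{1,0}b|^2\bigr)
 +\vartheta\bigl(|\partial_Aa|^2+|\nabla_A^{0,1}b|^2+\kappa|b|^2\bigr)\\
 &+2\re\ip{N\partial_Aa}{b},\\
 T={}&\vartheta F_0(|b|^2-|a|^2)+2\re\ip{F_2a}{b}.
\end{align*}
Moreover $Q\ge\eps|\nabla_A\Phi|^2-V|b|^2$, where $V=0$ on the end and
$V=|\kappa|+4|N|^2$ elsewhere.
\end{lemma}

\begin{proof}
By cutting off near $\rho=0$ we may assume that $\Phi$ has compact
support. We have $\db_A\db_Aa=F_2a+N\partial_Aa$ and
$|\db_A^*b|=|\nabla_A^{1,0}b|$. Hence
\[
 \|D_A\Phi\|^2=\int|\db_Aa|^2+|\nabla^{1,0}_Ab|^2
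 +2\re\ip{F_2a+N\partial_Aa}{b}.
\]
Since $d\omega=0$, Stokes' theorem gives the usual identities
\begin{gather*}
 \|\db_Aa\|^2=\|\partial_Aa\|^2-\int F_0|a|^2,\\
 \|\nabla^{1,0}_Ab\|^2=\|\nabla_A^{0,1}b\|^2+\int(\kappa+F_0)|b|^2 .
\end{gather*}
Applying them to a fraction $\vartheta$ of the first two terms proves
the formula, for any $\vartheta$.

On the end, $\sigma^1=(d\rho+i\rho\alpha)/\sqrt2$ and
$\sigma^2=\rho\theta/\sqrt2$ form a unitary basis of $\Lambda^{1,0}$.
By \eqref{eq:structure}, $(d\sigma^1)^{0,2}=0$ and
$(d\sigma^2)^{0,2}=\tau\,\alpha^{0,1}\wedge\bar\sigma^2$. Also
$\Omega=\sigma^1\wedge\sigma^2$ satisfies
$(d\Omega)^{2,1}=-i(\phi+2\alpha)\wedge\Omega$, so the connection form
of $\Lambda^{0,2}$ is $i(\phi+2\alpha)$. Therefore
\[
 |N|^2=\frac{s^2}{2\rho^2},\qquad \kappa=\frac{2W-4}{\rho^2}.
\]
Thus \eqref{eq:star} says that $\kappa>|N|^2$ on the end. Choose
$\vartheta$ so that $\vartheta^2\kappa>|N|^2$ there. The lower bound
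for $Q$, with $\eps$ small, follows from the Cauchy--Schwarz
inequality.
\end{proof}

Let $H^k_w$ be the space of sections $u$ with
$\rho^{j-w-2}\nabla^ju\in L^2$ for $0\le j\le k$. A homogeneous
section of size $\rho^\gamma$ lies in $H^k_w$ exactly when $\gamma>w$,
and $L^2=H^0_{-2}$. Up to a shift of weight, these are the usual
weighted spaces of the cylindrical metric, obtained by dividing our
metric by $\rho^2$. Multiplication maps $H^3_w\times H^3_{w'}$ to
$H^3_{w+w'}$, and the inclusion $H^3_w\subset H^2_{w'}$ is compact if
$w>w'$.

We use the standard linear theory \cite{LM}, \cite[Ch.~3]{Don}.
Consider a first order elliptic operator which is homogeneous under
dilations near $\rho=0$. Call $w$ \emph{critical} if it is the real
part of the degree of a nonzero homogeneous solution. If $w$ is not
critical, the operator is Fredholm from $H^{k+1}_w$ to $H^k_{w-1}$. If
$[w,w']$ contains no critical weight, then an element of $H^1_w$ whose
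image lies in $H^k_{w'-1}$ belongs to $H^{k+1}_{w'}$. Let $d^*$ be the
adjoint of $d$ in the cylindrical metric. For small $\delta>0$, the
operator $d^*\oplus d^+$ is Fredholm on 1-forms of class
$H^{k+1}_{\delta-1}$, and any such form can be made co-closed by
adding $dh$ with $h\in H^{k+2}_\delta$.

Fix such a $\delta<\min(1,\sqrt\eps/2)$. We take it smaller than
$|\mu|$ for each nonzero curl eigenvalue $\mu$, and smaller than
$1-\mu$ for each eigenvalue $\mu\in(0,1)$. Let $\chi(\rho)$ be a
cutoff supported in the end and equal to $1$ for $\rho\le\frac12$. Put
\begin{gather*}
 \cA^k=\{A'+\chi\eta:\ A'\in H^k_{\delta-1},\ d^*A'=0,\
 \eta\text{ a harmonic 1-form on }M\},\\
 \cA=\cA^3,\qquad \cS=H^3_{\delta-1}(\mathbb C\oplus\Lambda^{0,2}),
 \qquad \cY=H^2_{\delta-2}(\R\oplus\Lambda^{0,2}).
\end{gather*}

\begin{lemma}\label{le:linear}
{\rm(i)} The map $d^+:\cA\to\cY$ is injective. Its range $\cW$ is
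closed and has finite codimension at least $2$. Every $A\in\cA$
satisfies $\int F_0=0$.

{\rm(ii)} For harmonic $\eta$, the operator $D_{\chi\eta}$ has no
critical weight in $[-1,\delta-1]$.

{\rm(iii)} Let $A$ be a smooth 1-form with $d^+A\in H^k_{\delta-2}$.
Suppose either that $dA\in L^2$, or that $\rho\,dA\in L^2$ and
$\mu_+(g)\ge1$. Then $A-dh\in\cA^{k+1}$ for some smooth function $h$.
\end{lemma}

\begin{proof}
(i) For $A\in\cA$, Stokes' theorem gives
$\int dA\wedge\omega=\int dA\wedge dA=0$. The first equality says that
$\int F_0=0$. By the second, $d^+A=0$ implies $dA=0$, so $A=dh$.
Restricting to $\{\rho\}\times M$ and letting $\rho\to0$ shows that
$\eta=0$. Then $h$ is bounded and harmonic, and integration by parts
gives $A=0$. The range is closed and of finite codimension because
$d^*\oplus d^+$ is Fredholm. If $z$ is closed and compactly supported
and $z^+=d^+A$, then $\int z\wedge z=\int(z-dA)\wedge(z-dA)\le0$. So
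the codimension is at least $2$.

(ii) For $\Phi$ compactly supported in $\{\rho<\frac12\}$, Lemma
\ref{le:weitz}, Kato's inequality and \eqref{eq:hardy} give
$\|D_{\chi\eta}\Phi\|\ge\sqrt\eps\,\|\Phi/\rho\|$. Applying this to
$\rho^{-\gamma}\Phi$ we obtain
\[
 \|\rho^{-\gamma}D_{\chi\eta}\Phi\|\ge
 (\sqrt\eps-|\gamma|)\,\|\rho^{-\gamma-1}\Phi\| .
\]
If $\gamma-1$ were critical with $0\le\gamma\le\delta$, a homogeneous
solution cut off on a long interval of $\log\rho$ would violate this
inequality.

(iii) Compactly supported smooth forms span a complement to
$d^+\cA^{k+1}$. So there is $A_1\in\cA^{k+1}$ such that
$z=d(A-A_1)$ is anti-self-dual for small $\rho$. With $t=\log\rho$,
separation of variables gives
\[
 z=\sum_\mu e^{-\mu t}(dt\wedge\eta_\mu-\ast\eta_\mu),
\]
where the $\eta_\mu$ are co-closed forms on $M$ with
$\ast\,d\eta_\mu=\mu\eta_\mu$. The terms are orthogonal on each slice,
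and have size $\rho^{-2-\mu}$. If $z\in L^2$, only $\mu<0$ occurs. If
$\rho z\in L^2$, only $\mu<1$ occurs; the value $\mu=0$ is excluded
because $z$ is exact, and $0<\mu<1$ by hypothesis. In both cases
$z=dA_2$ for small $\rho$, where
$A_2=-\sum_{\mu<0}\mu^{-1}e^{-\mu t}\eta_\mu$ is of class
$H^{k+1}_{\delta-1}$. Hence $A-A_1-A_2=\eta+dh$ for small $\rho$, with
$\eta$ harmonic on $M$. Extend $h$ to $X$, subtract $dh$, and then
make the decaying part co-closed.
\end{proof}

For $\nu=(\nu_0,\nu_2)\in\cY$, the \df{Seiberg--Witten equations} are
\begin{equation}\label{eq:SW}
 D_A\Phi=0,\qquad d^+A+\bigl(|a|^2-|b|^2,\,-\bar ab\bigr)=\nu .
\end{equation}
On a solution, since
$\vartheta(|b|^2-|a|^2)^2+2|a|^2|b|^2\ge\frac12|\Phi|^4$, we have
\begin{equation}\label{eq:T}
 T\ge\tfrac12|\Phi|^4+\vartheta\nu_0(|b|^2-|a|^2)+2\re\ip{\nu_2a}{b}.
\end{equation}
Lemma \ref{le:weitz} therefore gives
\begin{equation}\label{eq:apriori}
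 \eps\|\nabla_A\Phi\|^2+\tfrac12\|\Phi\|_{L^4}^4\le
 C\bigl(\|V\|+\|\nu\|\bigr)\|\Phi\|_{L^4}^2 .
\end{equation}

\begin{lemma}\label{le:compact}
{\rm(i)} As $\nu$ ranges over a bounded subset of $\cY$, the solutions
of \eqref{eq:SW} in $\cA\times\cS$ form a bounded set.

{\rm(ii)} If $\nu$ is smooth and compactly supported, any smooth
solution with $dA\in L^2$ and $\nabla_A\Phi\in L^2$ is gauge
equivalent to one in $\cA\times\cS$.
\end{lemma}

\begin{proof}
In both cases $\Phi/\rho\in L^2$ and $\Phi\in L^4$ by
\eqref{eq:hardy}, and \eqref{eq:apriori} bounds $\|\nabla_A\Phi\|$ and
$\|\Phi\|_{L^4}$. To get decay, apply Lemma \ref{le:weitz} to
$\zeta\Phi$, where $\zeta=\chi(\rho/\rho_1)\min(\rho^{-\delta},n)$. We
have $|D_A(\zeta\Phi)|^2=\frac12|d\zeta|^2|\Phi|^2$, and $V=0$ on the
support of $\zeta$. By \eqref{eq:T},
\[
 \eps\|\nabla_A(\zeta\Phi)\|^2\le\delta^2\|\zeta\Phi/\rho\|^2
 +C\rho_1^\delta\|\nu\|_\cY\|\zeta\Phi\|^2_{L^4}+C(\rho_1),
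\]
with constants independent of $n$. For small $\rho_1$, Kato's
inequality and \eqref{eq:hardy} let us absorb the first two terms on
the right. Letting $n\to\infty$, we bound $\rho^{-\delta}\nabla_A\Phi$
and $\rho^{-\delta-1}\Phi$ in $L^2$, and $\rho^{-\delta}\Phi$ in
$L^4$. Hence $d^+A$ is bounded in $H^0_{\delta-2}$. In case (ii) we
now use Lemma \ref{le:linear}(iii) to arrange that $A\in\cA^1$. The
proof of Lemma \ref{le:linear}(i) shows that $d^+$ is injective with
closed range on $\cA^1$. So, writing $A=A'+\chi\eta$, we obtain a
bound on $\eta$, and bounds on $A'$ and then $\Phi$ in
$H^1_{\delta-1}$.

The rest is local regularity. Rescale each shell
$2^{-j-1}\le\rho\le2^{-j}$ to unit size and multiply $\Phi$ by
$2^{-j}$; this preserves the equations. On these shells and on the
compact piece, $A$ and $\Phi$ are uniformly bounded in $H^1$, and
$\nu$ in $H^2$. The Lichnerowicz formula \cite{Morgan} and Kato's
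inequality give $\Delta|\Phi|\le C(1+|\nu|)|\Phi|$ weakly, where
$\Delta$ is the positive Laplacian. Since $\nu$ is bounded in $L^4$,
Moser iteration bounds $\sup|\Phi|$ by the local $L^2$ norm. Elliptic
estimates now bound $A'$ and $\Phi$ successively in $W^{1,p}$ for all
finite $p$, in $H^2$, and in $H^3$. Every nonlinear term contains a
factor $\Phi$. So the $H^3$ norm of $(A',\Phi)$ on a shell with
$j\ge2$ is at most a fixed multiple of the sum of its $H^1$ norm and
the $H^2$ norm of $\nu$, both taken on a slightly larger shell.
Summing the squares with weights completes the proof.
\end{proof}

Let $\cZ$ be the set of $(A,\Phi)\in\cA\times\cS$ with $D_A\Phi=0$ and
$\Phi\not\equiv0$, modulo constant phases. Let $\pi:\cZ\to\cY$ be the
left side of the second equation in \eqref{eq:SW}.

\begin{lemma}\label{le:fredholm}
The space $\cZ$ is a Banach manifold. The map $\pi$ is smooth and
Fredholm of constant index, and it is proper over the connected open
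set $\cY\setminus\cW$.
\end{lemma}

\begin{proof}
The left side of \eqref{eq:SW} is $(D_{\chi\eta}\Phi,d^+A)$ plus
quadratic terms which factor through the compact inclusion
$H^3_{2\delta-2}\subset H^2_{\delta-2}$. By Lemma \ref{le:linear}, its
derivative is Fredholm at every point of $\cA\times\cS$, and so has
constant index.

The derivative of the first component is onto at points representing
$\cZ$, by the usual argument. By gauge invariance we may vary $A$ by
any compactly supported form. An element of the cokernel thus vanishes
where $\Phi\ne0$. It lies in the kernel of $D_A^*$, and so vanishes
everywhere by unique continuation. This proves the assertions other
than properness.

Suppose that $\pi(A_j,\Phi_j)\to\nu\notin\cW$. By Lemma
\ref{le:compact}, after passing to a subsequence, the $\eta_j$ and the
quadratic terms converge. Since $d^+$ and $D_{\chi\eta}$ are Fredholm,
a further subsequence of $(A_j,\Phi_j)$ converges. The limit has
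$\Phi\not\equiv0$ because $\nu\notin\cW$.
\end{proof}

Fix a constant $r>\sup V$. By Lemma \ref{le:linear}(i),
$(r,0)\notin\cW$. The following is Taubes' argument.

\begin{lemma}\label{le:unique}
The fiber $\pi^{-1}(r,0)$ is the single point $A=0$,
$\Phi=(\sqrt r,0)$.
\end{lemma}

\begin{proof}
For a solution, $F_0=r-|a|^2+|b|^2$ has integral zero. Therefore
\[
 \int T=\int\vartheta F_0^2+2|a|^2|b|^2
 \ge\int\vartheta(r-|a|^2)^2+2\vartheta r|b|^2 .
\]
As $2\vartheta r>\sup V$, Lemma \ref{le:weitz} forces $b=0$, $|a|^2=r$
and $d_Aa=0$. So $A$ is closed, hence zero, and $a$ is constant.
\end{proof}

On a closed manifold the index at this solution is zero for
topological reasons. Here it depends on the spectrum of curl.

\begin{lemma}\label{le:index}
At this point $d\pi$ is injective. It is surjective if and only if
$\mu_+(g)\ge1$.
\end{lemma}

\begin{proof}
Write the variation of $\Phi$ as $\sqrt r\,(u,v)$. Up to a constant
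factor in the first component, the linearization of \eqref{eq:SW} is
\[
 L(A,u,v)=\bigl(D_0(u,v)+iA^{0,1},\ d^+A+r(2\re u,-v)\bigr).
\]
We have $\ker d\pi=\ker L/\R(0,i,0)$, and the cokernels of $d\pi$ and
$L$ agree.

We first eliminate $A$. For $U=(f,v)$ with $f$ real, let $A_U$ be the
real 1-form with $iA_U^{0,1}=-D_0U$. Put
\begin{gather*}
 PU=d^+A_U+r(2f,-v),\\
 B(U,U')=\int2\vartheta(PU)_0f'-2\re\ip{(PU)_2}{v'} .
\end{gather*}
One integration by parts shows that $B$ extends from compactly
supported sections to a bounded bilinear form on $H^1_{-1}$. For
compactly supported $U$, apply Lemma \ref{le:weitz} to $A=tA_U$ and
$\Phi=(1+tf,tv)$. Then $D_A\Phi=O(t^2)$, and the terms of order $t^2$
give
\[
 B(U,U)\ge\int\eps\bigl(|df|^2+|A_U|^2+|\nabla v|^2\bigr)
 +4\vartheta rf^2+(2r-V)|v|^2 .
\]
By \eqref{eq:hardy}, $B$ is coercive on $H^1_{-1}$. In particular $P$
is elliptic.

Suppose that $L(A,u,v)=0$ with $(u,v)\in H^1_{-1}$, and with no growth
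condition on $A$. For $U=(\re u,v)$ the equations say that
$A+d\im u=A_U$ and $PU=0$. Coercivity gives
\begin{equation}\label{eq:kernel}
 U=0,\qquad A=-d\im u .
\end{equation}
If $A\in\cA$, it follows that $A=0$ and that $u$ is an imaginary
constant. So $d\pi$ is injective.

Assume that $\mu_+(g)\ge1$. Since $L$ has closed range, it suffices to
solve $L(A,u,v)=(\sigma,\nu)$ for smooth compactly supported data.
Write $\sigma=iA_\sigma^{0,1}$ with $A_\sigma$ real. The Lax--Milgram
theorem gives $U=(f,v)\in H^1_{-1}$ with $PU=\nu-d^+A_\sigma$.
Elliptic estimates on rescaled shells show that $U\in H^k_{-1}$ for
all $k$. With $A=A_\sigma+A_U$, the triple $(A,f,v)$ solves the
equation, and
\[
 A\in L^2,\qquad \rho\,dA\in L^2,\qquad d^+A=\nu-r(2f,-v)\in\cY .
\]
By Lemma \ref{le:linear}(iii), $A-dh\in\cA$ for some $h$. Then
$dh\in L^2$, so $h\in H^1_{-1}$ by \eqref{eq:hardy}. The triple
$(A-dh,f+ih,v)$ solves the same equation. Its first component shows
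that $D_0(f+ih,v)\in H^2_{\delta-2}$. By Lemma \ref{le:linear}(ii),
$(f+ih,v)\in\cS$. Thus $L$ is onto.

Conversely, let $\eta_\mu$ be a curl eigenform with $0<\mu<1$, and put
$A_\mu=\chi\rho^{-\mu}\eta_\mu$. This form has size $\rho^{-1-\mu}$,
and $d^+A_\mu$ has compact support. Since $\delta<1-\mu$, we have
$L(A_\mu,0,0)\in H^2_{\delta-2}$. If this were equal to $L(A,u,v)$
with $(A,u,v)\in\cA\times\cS$, then \eqref{eq:kernel} would give
$dA_\mu=dA\in L^2$. But $dA_\mu$ has size $\rho^{-2-\mu}$ and is not
in $L^2$.
\end{proof}

These lemmas yield a spectral test for tightness.

\begin{theorem}\label{th:criterion}
Assume \eqref{eq:star}. If $\mu_+(g)\ge1$, then $\xi$ is tight. If
$M=S^3$, the converse also holds.
\end{theorem}

\begin{proof}
Let $\mu_+(g)\ge1$. By Lemmas \ref{le:fredholm}, \ref{le:unique} and
\ref{le:index}, on any cap the map $\pi$ has index zero, and its mod 2
degree \cite{Smale} over $\cY\setminus\cW$ is one. So \eqref{eq:SW}
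has a solution for every $\nu\notin\cW$. Assuming that $\xi$ is
overtwisted, we build a cap on which this fails.

In a Darboux ball disjoint from an overtwisted disk, take a Legendrian
$(2,5)$ torus knot with Thurston--Bennequin number $3$. Attach a
Weinstein handle along it. The resulting cobordism contains a closed
surface of square $2$, and its convex boundary is still overtwisted.
Follow it by the cobordism of Theorem \ref{th:EH}. The union is
obtained from $S^3\times[0,1]$ by attaching handles of index at least
$2$, so it is simply connected. Extend its concave side by the
symplectization of $M$. Extend its convex side, using the
symplectization $\R^4\setminus\{0\}$ of $S^3$, up to a large round
sphere. Close it there with the complement of a Darboux ball in a
K\"ahler product $S^2\times\Sigma$. Here $S^2$ is round and large, and
$\Sigma$ is a sphere containing a flat cylinder $S^1\times[0,\ell]$
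away from the projection of the ball. This last piece contains a
second surface of positive square.

After rescaling $\omega$ we have a cap $X$. It contains a K\"ahler
neck $S^2\times S^1\times[0,\ell]$ on which $N=0$ and $\kappa$ is a
positive constant $\kappa_0$. The geometry off the neck is independent
of $\ell$. Let $\psi:X\to[0,1]$ be supported in the neck and equal to
$1$ over $[1,\ell-1]$, and put $\nu=(-\kappa_0\psi,0)$. Since
$\int\nu_0\ne0$, we have $\nu\notin\cW$, so there is a solution. On
the neck $Q\ge\vartheta\kappa_0|b|^2$, and \eqref{eq:T} gives
$Q+T\ge\frac12|\Phi|^4$. Off the neck,
$Q+T\ge\frac12|\Phi|^4-V|b|^2$. As $\int(Q+T)=0$, the norm
$\|\Phi\|_{L^4}$ is bounded independently of $\ell$. But $\int F_0=0$
gives
\[
 \kappa_0\int\psi=\int|b|^2-|a|^2\le
 \mathrm{Vol}(X)^{1/2}\|\Phi\|^2_{L^4}=O(\sqrt\ell),
\]
and the left side grows linearly in $\ell$. This contradiction shows
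that $\xi$ is tight.

Conversely, let $\xi$ be tight on $S^3$, and suppose that
$\mu_+(g)<1$. By Theorem \ref{th:eli}, the cone over $M$ is
symplectomorphic to $\R^4\setminus\{0\}$ by a map commuting with
dilations. So a suitably scaled K3 surface $\bar X$, minus a point, is
a cap $X$. By Lemma \ref{le:index}, $\pi$ has negative index. Its
image in $\cY\setminus\cW$ is closed, and has empty interior by the
Sard--Smale theorem. Hence there is a smooth compactly supported $\nu$
for which \eqref{eq:SW} has no solution in $\cA\times\cS$.

Modify the compatible almost complex structure of the cone inside
$\{\rho<1\}$ so that it extends smoothly over $0\in\R^4$. Dilating
gives compatible structures $J_j$ on $\bar X$ which agree with that of
$X$ on $\{\rho\ge1/j\}$. The Seiberg--Witten invariant of the
canonical spin$^c$ structure of $\bar X$ is $\pm1$ \cite{Taubes}, so
\eqref{eq:SW} has a solution $(A_j,\Phi_j)$ on each $(\bar X,J_j)$.
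The estimate \eqref{eq:apriori} holds there, provided $V$ is replaced
by $Cj^2$ on the region $\{\rho\le1/j\}$. This region has volume
$O(j^{-4})$, so $\|V\|$ stays bounded. Hence
$\|\nabla_{A_j}\Phi_j\|$ and $\|\Phi_j\|_{L^4}$ are bounded, and so is
$\|dA_j\|\le C\|d^+A_j\|$. By the standard local compactness theorem
for the equations, a subsequence converges modulo gauge, smoothly on
compact subsets of $X$. The limit is a solution with $dA$ and
$\nabla_A\Phi$ in $L^2$. By Lemma \ref{le:compact}(ii), this
contradicts the choice of $\nu$.
\end{proof}

We now drop the assumption \eqref{eq:star}.

\begin{theorem}\label{th:principal}
Suppose that $\Scal>2$. If $\alpha$ is principal, or more generally if
$\mu_+(g)\ge1$, then $\xi$ is tight. If $M=S^3$, then $\xi$ is tight
if and only if every 1-form $\beta$ satisfies
\[
 \int_M\beta\wedge d\beta\ \le\
 \int_M d\beta(e_1,e_2)^2+2\,|\iota_Rd\beta|^2 .
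\]
\end{theorem}

\begin{proof}
By \eqref{eq:curv} and \eqref{eq:scale}, $4W_2-s_2^2-8=2(\Scal-2)>0$.
So Theorem \ref{th:criterion} applies to $g_2$. The first claim
follows from \eqref{eq:mono}. By \eqref{eq:Ec}, the displayed
inequality says that $\mu_+(g_2)\ge1$.
\end{proof}

\section{Curvature and tight energy minima}

With more curvature, the hypothesis on energy holds automatically.

\begin{theorem}\label{th:scal}
If $\Scal\ge6$, the universal cover of $(M,\xi)$ is contactomorphic to
$(S^3,\xi_{\rm std})$. If $\Scal\ge8$, then in addition $\alpha$ is
principal, so that $R$ is a tight energy minimizer.
\end{theorem}

\begin{proof}
We identify the universal cover as in \cite{BC}. By Perelman's work
\cite{Per}, a closed orientable 3-manifold of positive scalar
curvature is a connected sum of spherical space forms and copies of
$S^1\times S^2$. So some finite cover $\tilde M$ has free fundamental
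group. Proposition \ref{pr:gap} applies to $\tilde M$ and gives
$b_1(\tilde M)=0$. Thus $\tilde M$ is simply connected, and is $S^3$.
The same proposition gives $\mu_+>1$ on $\tilde M$. The lifted contact
structure is tight by Theorem \ref{th:principal}, and standard by
Theorem \ref{th:eli}. The last claim is part of Proposition
\ref{pr:gap}.
\end{proof}

\begin{corollary}\label{co:CR}
Suppose that a closed connected pseudohermitian 3-manifold has
positive Webster curvature and $\min W\ge2\max|A_{11}|$. Then its
universal cover is contactomorphic to $(S^3,\xi_{\rm std})$.
\end{corollary}

\begin{proof}
A pseudohermitian structure $(\alpha,J)$ determines the compatible
metric $g=\alpha^2+\frac12d\alpha(\cdot,J\cdot)$. For $c=4/\min W$ we
have $W_c\ge4$ and $s_c\le2$. By \eqref{eq:curv}, $g_c$ has scalar
curvature at least $6$.
\end{proof}

Inequalities between $W$ and $|A_{11}|$ were studied by Cao, Chang and
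Chen \cite{CCC}. Case and Yang \cite{CY} reach the conclusion of the
corollary from integral conditions, but assume that every finite cover
is embeddable. That assumption already implies tightness.

\begin{theorem}\label{th:ricci}
If $\Ric\ge\frac12g$, the universal cover of $(M,\xi)$ is
contactomorphic to $(S^3,\xi_{\rm std})$.
\end{theorem}

\begin{proof}
By Hamilton's theorem \cite{Ham} we may pass to the universal cover
and assume that $M=S^3$. For a co-closed 1-form $\beta$, Bochner's
formula and the inequality $|\nabla^g\beta|^2\ge\frac12|d\beta|^2$
give, as in \cite{GM},
\[
 \|d\beta\|^2\ge\tfrac12\|d\beta\|^2+\tfrac12\|\beta\|^2 .
\]
Hence $\mu_+(g_3)\ge\mu_+(g)\ge1$. By \eqref{eq:curv}, $s^2\le\frac34$
and $W\ge\frac54$, so $4W_3-s_3^2\ge15-\frac{27}4>8$. Now apply
Theorem \ref{th:criterion} to $g_3$, and then Theorem \ref{th:eli}.
\end{proof}

The hypothesis of Theorem \ref{th:ricci} allows negative sectional
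curvature, for instance on the Berger spheres with $s=0$ and
$\frac54\le W<\frac32$. It is implied by the hypotheses of the sphere
theorems in \cite{EKM,GH}:

\begin{proposition}\label{pr:pinch}
If $0<K/4\le\sec\le K$ for a constant $K$, then $K\ge1$. In particular
$\Ric\ge\frac12g$.
\end{proposition}

\begin{proof}
Put $x=\sec(\xi)$, $y=1-s^2$, $m=|\nabla^g_R\tau|$ and
$v=|\Ric(R,\cdot)|_\xi|$. By \eqref{eq:gauss}, $|Z\tau|=v$ and
$2W-2=x+y$. Also $\nabla_R\tau=\nabla^g_R\tau-2i\tau$. Lemma
\ref{le:comm} with $n=2$ gives
\begin{equation}\label{eq:pinch}
 \int v^2+4sm\ \ge\ \int4s^2(x+y).
\end{equation}
On a unit vector, the form $G=\frac12\Scal\,g-\Ric$ equals the
sectional curvature of the orthogonal plane. So $K/4\le G\le K$. We
have $G(R,R)=x$, and by \eqref{eq:gauss} the eigenvalues of $G|_\xi$
are $y\pm m$.

Suppose that $K<1$. Then $m\le K-y<s^2$, and $m\le\frac35y$. The
Cauchy--Schwarz inequality for $K-G$ and for $G-K/4$ gives
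\[
 v^2\le(K-x)(K-y+m)\le\tfrac32s^2,\qquad
 v^2\le(x-\tfrac K4)(y+m-\tfrac K4)<\tfrac34x .
\]
We also have $m\le sy$. This is clear if $s\ge\frac35$, and otherwise
it follows from $s\le y$. Where $s^2\ge\frac3{16}$, we conclude that
$v^2+4sm<4s^2(x+y)$. Where $s^2<\frac3{16}$, we have
$x+y\ge\frac54y>1$, and again
$v^2+4sm\le\frac32s^2+4s^3<4s^2(x+y)$. This contradicts
\eqref{eq:pinch}.
\end{proof}

Finally, the constants in Theorem \ref{th:scal} and Corollary
\ref{co:CR} cannot be lowered.

\begin{proposition}\label{pr:sharp}
For each $\epsilon>0$ there are compatible metrics on $S^3$ such that
\begin{itemize}
\item[(i)] $\Scal>6-\epsilon$ and $\min W>(2-\epsilon)\max s$, but
$\xi$ is overtwisted;
\item[(ii)] $\Scal>8-\epsilon$, but a volume-preserving diffeomorphism
lowers the energy of $R$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Fix $k>1$. Let $\psi:[0,\infty)\to[0,1]$ be smooth, equal to $0$
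near $0$, and equal to $1$ outside a small neighborhood of $0$. Solve
$f''=-(2-\psi)f$ with $f(0)=0$ and $f'(0)=1$, up to the first zero
$\ell/2$ of $f'$. Extend $f$ and $\psi$ to $[0,\ell]$ by reflection.
Let $u_1$ be the solution of
\begin{equation}\label{eq:sturm}
 (u'/f)'+2k\psi\,u/f=0
\end{equation}
which equals $2\int_0^zf$ near $z=0$, and put $u_2(z)=u_1(\ell-z)$.
The constant $(u_1u_2'-u_2u_1')/f$ is analytic in $k$ and nonzero at
$k=0$. After an arbitrarily small change of $k$, it is nonzero. On
$(0,\ell)\times(\R/2\pi\mathbb Z)^2$, declare
\[
 \alpha=u_1\,dx+u_2\,dy,\qquad \theta^1=dz,\qquad
 \theta^2=\tfrac12(u_1'\,dx+u_2'\,dy)
\]
to be an oriented orthonormal coframe. Then
$d\alpha=2\theta^1\wedge\theta^2$.

Near $z=0$ we have $u_2=C+C'u_1$ with $C\neq0$. In terms of
$\tilde x=x+C'y$, we get $\alpha=C\,dy+u_1\,d\tilde x$ and
$g=dz^2+f^2d\tilde x^2+\alpha^2$, with $f=\sin(\sqrt2z)/\sqrt2$. So
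$\alpha$ and $g$ extend smoothly when the $x$-circle is collapsed at
$z=0$. The same holds for the $y$-circle at $z=\ell$, and the
resulting manifold is $S^3$. Equation \eqref{eq:structure} holds with
$\phi=(f'/f)\theta^2-\frac12k\psi\,\alpha$ and
$\tau=\frac i2k\psi$. Therefore
\[
 2W=2+(k-1)\psi\ge2,\qquad s\le k/2 .
\]
The metric $g_4$ has $\Scal\ge14-8k^2$ and $\min W\ge(2/k)\max s$. For
$k$ near $1$ these are the required bounds.

The quadratic form of \eqref{eq:sturm}, evaluated on $u=f^2$, is
\[
 \int_0^\ell\frac{(u')^2-2k\psi u^2}{f}\,dz
 =2\int_0^\ell\bigl(2-(1+k)\psi\bigr)f^3\,dz .
\]
This is negative if the set where $\psi\neq1$ is small enough. It
remains negative when $u$ is cut off sufficiently near the endpoints.
By Sturm's theorem, $u_1$ has a zero $z_0\in(0,\ell)$. The disk
$\{z\le z_0,\ y=0\}$ is then overtwisted.

(ii) For any $c_1,c_2>0$, the group $SU(2)$ has a left-invariant
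coframe with
\[
 d\alpha=2\theta^1\wedge\theta^2,\qquad
 d\theta^1=c_1\theta^2\wedge\alpha,\qquad
 d\theta^2=c_2\,\alpha\wedge\theta^1 .
\]
Declare it orthonormal. By \eqref{eq:structure}, $2W=c_1+c_2$ and
$2s=|c_1-c_2|$. For $c_1=2-t$ and $c_2=4-t$, with $t>0$ small, we get
$\Scal=8-4t$. A right translation carries $\alpha$ to a multiple of
$\theta^1$, which is a curl eigenform with eigenvalue $2-t$. The
translation preserves volume and helicity, so it multiplies the energy
by $(2-t)/2<1$.
\end{proof}

We do not expect the constant in Theorem \ref{th:ricci} to be optimal.
Our method does not reach the following statement, since positive
Ricci curvature alone does not give \eqref{eq:star} for any of the
metrics $g_c$.

\begin{conjecture}
A contact structure on a closed 3-manifold is tight if it has a
compatible metric of positive Ricci curvature.
\end{conjecture}

\small
\begin{thebibliography}{99}

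\bibitem{AK} V.~Arnold and B.~Khesin.
{\em Topological Methods in Hydrodynamics}. Springer, 1998.

\bibitem{Blair} D.~Blair.
{\em Riemannian Geometry of Contact and Symplectic Manifolds}.
Birkh\"auser, 2002.

\bibitem{BC} V.~Bour and G.~Carron.
A sphere theorem for three dimensional manifolds with integral pinched
curvature. arXiv:1408.7091.

\bibitem{CCC} H.-D.~Cao, S.-C.~Chang and C.-W.~Chen.
$C_0$-positivity and a classification of closed three-dimensional CR
torsion solitons. arXiv:1902.11264.

\bibitem{CY} J.~Case and P.~Yang.
A CR invariant sphere theorem. arXiv:2204.02333.

\bibitem{CC} J.-H.~Cheng and H.-L.~Chiu.
Monopoles and contact 3-manifolds. arXiv:math/9905066.

\bibitem{CH} S.~S.~Chern and R.~Hamilton.
On Riemannian metrics adapted to three-dimensional contact manifolds.
In {\em Lecture Notes in Math.} 1111, 279--308. Springer, 1985.

\bibitem{Don} S.~Donaldson.
{\em Floer Homology Groups in Yang--Mills Theory}.
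Cambridge University Press, 2002.

\bibitem{Eli} Y.~Eliashberg.
Contact 3-manifolds twenty years since J.~Martinet's work.
{\em Ann. Inst. Fourier}, 42:165--192, 1992.

\bibitem{EG} J.~Etnyre and R.~Ghrist.
Contact topology and hydrodynamics I.
{\em Nonlinearity}, 13:441--458, 2000.

\bibitem{EH} J.~Etnyre and K.~Honda.
On symplectic cobordisms. {\em Math. Ann.}, 323:31--39, 2002.

\bibitem{EKM} J.~Etnyre, R.~Komendarczyk and P.~Massot.
Tightness in contact metric 3-manifolds.
{\em Invent. Math.}, 188:621--657, 2012.

\bibitem{GM} S.~Gallot and D.~Meyer.
Op\'erateur de courbure et laplacien des formes diff\'erentielles
d'une vari\'et\'e riemannienne.
{\em J. Math. Pures Appl.}, 54:259--284, 1975.

\bibitem{GH} J.~Ge and Y.~Huang.
$1/4$-pinched contact sphere theorem. arXiv:1304.5224.

\bibitem{GK} R.~Ghrist and R.~Komendarczyk.
Overtwisted energy-minimizing curl eigenfields.
{\em Nonlinearity}, 19:41--51, 2006.

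\bibitem{Ham} R.~Hamilton.
Three-manifolds with positive Ricci curvature.
{\em J. Differential Geom.}, 17:255--306, 1982.

\bibitem{KM} P.~Kronheimer and T.~Mrowka.
Monopoles and contact structures.
{\em Invent. Math.}, 130:209--255, 1997.

\bibitem{LM} R.~Lockhart and R.~McOwen.
Elliptic differential operators on noncompact manifolds.
{\em Ann. Scuola Norm. Sup. Pisa}, 12:409--447, 1985.

\bibitem{Morgan} J.~Morgan.
{\em The Seiberg--Witten Equations and Applications to the Topology of
Smooth Four-Manifolds}. Princeton University Press, 1996.

\bibitem{PS} D.~Peralta-Salas and R.~Slobodeanu.
Energy minimizing Beltrami fields on Sasakian 3-manifolds.
arXiv:1806.01164.

\bibitem{Per} G.~Perelman.
Ricci flow with surgery on three-manifolds. arXiv:math/0303109.

\bibitem{Smale} S.~Smale.
An infinite dimensional version of Sard's theorem.
{\em Amer. J. Math.}, 87:861--866, 1965.

\bibitem{Taubes} C.~H.~Taubes.
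The Seiberg--Witten invariants and symplectic forms.
{\em Math. Res. Lett.}, 1:809--822, 1994.

\end{thebibliography}

\end{document}
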